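\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{obs}{Observation}
\newtheorem{propos}{Proposition}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}

\title{Coloring unit distance graphs of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $d\ge 2$ there are finite subsets of $\R^d$ whose unit
distance graphs have arbitrarily large girth and the same chromatic number as
the whole space. This answers, in every dimension, the question of how far
large girth lowers the chromatic number of unit distance graphs, which goes
back to Erd\H{o}s. The points are the values, at a generic complex number of
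modulus one, of a random family of polynomials.
\end{abstract}

\section{Introduction}

The \emph{unit distance graph} $U(S)$ of a set $S\subseteq\R^d$ has vertex set
$S$, two points being adjacent if and only if they are at distance one. The
\emph{chromatic number of the space}, $\chi(\R^d)$, is the chromatic number of
$U(\R^d)$. The \emph{girth} of a graph is the length of its shortest cycle,
and its \emph{independence ratio} is the largest proportion of its vertices
that lie in one independent set. A \emph{homomorphism} between graphs is a map
of the vertices which takes edges to edges.

In 1975 Erd\H{o}s \cite{Er75} asked whether unit distance graphs of large
girth in the plane are $3$-colorable. O'Donnell \cite{OD} showed that four
colors may be needed. This left open the problem of how large the chromatic
number of such graphs can be, in the plane and in higher dimensions (see
\cite{Ku,AK,BD}). We show that the trivial upper bound $\chi(\R^d)$ is always
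attained.

\begin{thm}\label{thm:main}
For every $d\ge2$ there is a constant $C$ such that for every $g\ge3$ there is
a set $S\subset\R^d$ of at most $C^g$ points for which $U(S)$ has girth larger
than $g$, maximum degree at most $C$ and chromatic number $\chi(\R^d)$.
\end{thm}

By the theorem of de Grey \cite{dG}, the plane therefore contains unit distance
graphs of arbitrarily large girth that need five colors, and by the recent
preprint \cite{OAI} it contains ones that need six. The number of points is
optimal up to the value of $C$. Indeed, a graph that needs four colors has a
subgraph of minimum degree at least three, and hence at least $2^{g/2}$
vertices if its girth exceeds $g$.

Theorem~\ref{thm:main} follows from the fact that any unit distance graph can
be replaced by one of large girth with the same coloring properties.

\begin{thm}\label{thm:hom}
Let $d\ge2$, let $P\subset\R^d$ be finite and nonempty, and let $r\ge1$ and
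$\varepsilon>0$. There is a constant $C$ such that for every $g\ge3$ there is a
nonempty set $S\subset\R^d$ of at most $C^g$ points with the following
properties.
\begin{enumerate}[(a)]
\item $U(S)$ has girth larger than $g$ and maximum degree at most $C$.
\item $U(S)$ has a homomorphism to $U(P)$. If $U(S)$ has a homomorphism to a
graph $F$ with at most $r$ vertices, then so does $U(P)$.
\item The independence ratio of $U(S)$ exceeds that of $U(P)$ by at most
$\varepsilon$.
\end{enumerate}
\end{thm}

The same proof shows that every Euclidean Ramsey theorem has a sparse version,
with no increase in the dimension.

\begin{thm}\label{thm:ramsey}
Let $d\ge2$ and let $X\subset\R^d$ be a finite set of at least two points.
Suppose that every $r$-coloring of $\R^d$ contains a monochromatic congruent
copy of $X$. Then for every $g$ there is a finite set $S\subset\R^d$ such that
every $r$-coloring of $S$ contains such a copy, while the hypergraph of all
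congruent copies of $X$ in $S$ has girth larger than $g$.
\end{thm}

Throughout, $\T$ is the set of complex numbers of modulus one,
$[r]=\{1,\dots,r\}$, and logarithms are natural.

\section{Background and Motivation}

Determining $\chi(\R^2)$ is the Hadwiger--Nelson problem, whose history is told
in \cite{So}. The upper bound is seven. The lower bound was raised from four to
five by de Grey \cite{dG}, and to six in \cite{OAI}. In high dimensions
Raigorodskii \cite{Ra} proved that $\chi(\R^d)\ge(1.239+o(1))^d$, and a preprint
of Davies \cite{Da26} improves this to $(2+o(1))^d$. None of these bounds is
used in the proofs of our theorems.

The small graphs which witness lower bounds in the plane are full of triangles,
and it is natural to ask whether short cycles are the reason that many colors
are needed. For abstract graphs they are not, by a classical theorem of
Erd\H{o}s \cite{Er59}. For unit distance graphs in the plane, Wormald \cite{Wo}
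found a $4$-chromatic example of girth five, and O'Donnell \cite{OD} found
$4$-chromatic examples of arbitrarily large girth. As far as we know, four has
remained the best bound for large girth. After de Grey's work, Soifer
\cite{So} asked for a $5$-chromatic example that is merely triangle-free.

In high dimensions, Kupavskii \cite{Ku} obtained girth larger than $g$ together
with chromatic number $(c_g+o(1))^d$, where $c_g>1$ tends to one as $g$ grows.
The problem was raised again by Alon and Kupavskii \cite{AK}, and Buci\'c and
Davies \cite{BD} proved the bound $(1.074+o(1))^d$ for all $g$. These two bounds
concern subgraphs of $U(S)$, so that a pair at distance one may be declared a
non-edge. Theorem~\ref{thm:main} is best possible under either convention, and
combined with \cite{Da26} it gives $(2+o(1))^d$. Similarly, D\'ucz and Varga
\cite{DV} showed that a unit distance graph in the plane can have independence
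ratio below $1/4$, and Theorem~\ref{thm:hom} adds large girth to their result.

For abstract graphs, Theorem~\ref{thm:hom}(b) corresponds to the sparse
incomparability lemma of Ne\v{s}et\v{r}il and R\"odl \cite{NR}, in the form
given by Ne\v{s}et\v{r}il and Zhu \cite{NZ}. There one replaces every vertex by
a large independent set and every edge by a complete bipartite graph, and
passes to a sparse random subgraph. Buci\'c and Davies realize such blow-ups of
orthogonality graphs by doubling the dimension. In the plane this route is
closed, since even $K_{2,3}$ is not a unit distance graph.

We find a substitute for the blow-up by using the \emph{polynomial embeddings}
with which Alon and Feldheim \cite{AF} drew outerplanar graphs. Their idea is to
record a combinatorial code of each vertex in the coefficients of a polynomial
whose variables range over $\T$. The code is arranged so that the edges have
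the intended lengths for all values of the variables, and a generic
substitution then creates no accidental coincidences. Our codes are words whose
letters are points of $P$. They yield a graph in which every vertex lies in
many copies of $U(P)$, while few short cycles pass through more than one copy.

This graph is an induced subgraph of a Cartesian power of $U(P)$. That such
powers are unit distance graphs is known, see Horvat and Pisanski \cite{HP}.
Their Ramsey properties were studied by Axenovich, Liu and Sagdeev \cite{ALS}
and by Alm\'asi, Axenovich and Sagdeev \cite{AAS}. The latter paper uses the
middle layers of the cube, which are the two-letter case of our set of words.
Finally, since all unit distances count as edges, we may sample only vertices.
We control the colorings of the sample by the container method
\cite{KW,BMS,ST}, in the manner of Nenadov and Steger \cite{NS}. H\`an, Retter,
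R\"odl and Schacht \cite{HRRS} used that method to obtain other Ramsey
structures of large girth.

\section{Preliminaries}

{\bf Hypergraphs and rules.} Let $k\ge2$. A \emph{$k$-graph} is a hypergraph
whose edges have $k$ vertices each. A \emph{cycle} of length $\ell\ge2$ consists
of distinct vertices $v_1,\dots,v_\ell$ and distinct edges $e_1,\dots,e_\ell$
with $v_j,v_{j+1}\in e_j$, the indices being taken modulo $\ell$. The girth is
the least length of a cycle, and is infinite if there is none. A cycle is
\emph{loose} if $\ell\ge3$ and its edges cover exactly $(k-1)\ell$ vertices. In
a graph all cycles are loose.

\begin{obs}\label{obs:loose}
If no two edges of a $k$-graph share more than one vertex, then every shortest
cycle in it is loose.
\end{obs}
\begin{proof}
There are no cycles of length two, and consecutive edges $e_{j-1},e_j$ of a
cycle meet only in $v_j$. A shortest cycle is also a shortest cycle of the
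bipartite vertex-edge incidence graph, so distances along it are distances in
that graph. Two non-consecutive edges are thus at distance at least four in the
incidence graph, and are disjoint.
\end{proof}

To treat our three theorems together, define a \emph{rule with $r$ colors} to be
a family $\cA$ of $k$-element multisets of $[r]$, which we regard as forbidden.
There are at most $2^{r^k}$ such rules. A set $Y$ of vertices of a $k$-graph $G$
is \emph{$\cA$-colorable} if there is a map $Y\to[r]$ under which no edge
contained in $Y$ receives a multiset from $\cA$. We write
$$\beta_\cA(G)=\max\{|Y|/|V(G)|\ :\ Y\text{ is $\cA$-colorable}\}.$$

\medskip\noindent
{\bf Configurations.} Let $\cX$ be a finite or countable family of $k$-point
subsets of $\R^d$. For $S\subset\R^d$, let $H_\cX(S)$ be the $k$-graph on $S$
whose edges are all the subsets of $S$ congruent to a member of $\cX$. If $\cX$
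consists of one pair at distance one, then $H_\cX(S)=U(S)$. All three theorems
reduce to the next statement.

\begin{propos}\label{prop:main}
Let $d\ge2$, let $\cX$ be as above, let $P\subset\R^d$ be finite and nonempty,
and let $r\ge1$ and $0<\varepsilon<1$. There is a constant $C$ such that for
every $g\ge3$ there is a nonempty set $S\subset\R^d$ of at most $C^g$ points
with the following properties.
\begin{enumerate}[(a)]
\item $H_\cX(S)$ has girth larger than $g$ and maximum degree at most $C$.
\item Some map from $S$ to $P$ is an isometry on each edge of $H_\cX(S)$.
\item $\beta_\cA(H_\cX(S))\le\beta_\cA(H_\cX(P))+\varepsilon$ for every rule
$\cA$ with $r$ colors.
\end{enumerate}
\end{propos}

From now on $\cX$, $P$, $r$ and $\varepsilon$ are fixed. We put $G=H_\cX(P)$ and
$n=|P|$, and denote the number of edges of $G$ by $h$. If $h=0$ we may take
$S=P$, so we assume that $h\ge1$, and hence that $n\ge2$.

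\medskip\noindent
{\bf Words, blocks and the $k$-graph $\Gamma$.} Let $m$ be a positive integer,
to be chosen later, and set
$$D=m+1,\qquad N=nm+1.$$
Let $W$ be the set of all \emph{words} $v=(v(1),\dots,v(N))\in P^N$ in which one
letter of $P$ occurs $m+1$ times and every other letter occurs $m$ times. The
letter occurring $m+1$ times is denoted by $\pi(v)$. We write $w=|W|$. By
rearranging the occurrences of two letters we see that
$w\ge\binom{2m+1}{m}\ge2^m$.

Choose a position $i\in[N]$, and fill the other $nm$ positions so that every
letter occurs $m$ times. The $n$ ways of filling position $i$ give $n$ words of
$W$. We call this set of words a \emph{block}, and $i$ its \emph{free position}.
Every word $v$ of the block has $\pi(v)=v(i)$, so $\pi$ maps the block
bijectively onto $P$.

\begin{obs}\label{obs:blocks}
The blocks have the following properties.
\begin{enumerate}[(i)]
\item Every word lies in exactly $D$ blocks, and there are $wD/n$ blocks.
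\item Two distinct words lie in a common block if and only if they differ in
exactly one position, and this block is then unique.
\item A set of words, any two of which differ in exactly one position, is
contained in a block.
\end{enumerate}
\end{obs}
\begin{proof}
The blocks containing $v$ correspond to the $D$ positions at which $v$ has the
letter $\pi(v)$, which gives (i). Suppose that $u,v\in W$ differ only at $i$.
The letter $u(i)$ occurs more often in $u$ than in $v$, so $u(i)=\pi(u)$. Hence
$u$ lies in a block with free position $i$, and this is the only block
containing both words. The converse in (ii) is clear. For (iii), if $v$ and $v'$
differ from $u$ only at $i$ and only at $i'$ respectively, and $i\ne i'$, then
$v$ and $v'$ differ in two positions. So all words of the set agree outside a
single position, and (ii) applies.
\end{proof}

Let $\Gamma$ be the $k$-graph on $W$ whose edges are the subsets of blocks that
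$\pi$ maps to edges of $G$. Each edge of $\Gamma$ lies in a unique block, and
each block induces a copy of $G$.

\medskip\noindent
{\bf Containers.} For a $k$-graph $H$, let $\Delta_\ell(H)$ be the largest number
of edges containing a given set of $\ell$ vertices. A set of vertices is
\emph{independent} if it contains no edge. We need the following standard tool.

\begin{propos}\label{prop:containers}
For every $k\ge2$ and $c,\delta>0$ there is a constant $C_0>0$ with the following
property. Let $D\ge2$, and let $H$ be a $k$-graph on a set $V$ of $M$ vertices,
with $\Delta_1(H)\le cD$ and $\Delta_2(H)\le c$. Then one can assign to every
$T\subseteq V$ a set $f(T)\subseteq V$ spanning at most $\delta DM$ edges, so that
every independent set $I$ has a subset $T$ with
$$|T|\le C_0D^{-1/(k-1)}M\qquad\text{and}\qquad I\subseteq T\cup f(T).$$
\end{propos}
\begin{proof}
For $k=2$, which is the only case needed for Theorems~\ref{thm:main}
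and~\ref{thm:hom}, we recall the argument of Kleitman and Winston \cite{KW}. Fix
an ordering of $V$. Given any $I\subseteq V$, start with $A=V$ and $T=\emptyset$.
As long as $A$ spans more than $\delta DM$ edges, take the first vertex $v$ of
maximum degree in $H[A]$ and remove it from $A$. If $v\in I$, also add $v$ to $T$
and remove its neighbors from $A$. Let $f(I)$ be the final set $A$. Each addition
to $T$ removes more than $2\delta D$ vertices, so $|T|\le M/(2\delta D)$. The
procedure runs identically on the inputs $I$ and $T$, so $f(T)=f(I)$. If $I$ is
independent, then $I\subseteq T\cup A$ at every stage, as required.

For general $k$ we use the theorem of Balogh, Morris and Samotij
\cite[Theorem~2.2]{BMS}. It states that for all $k$ and $c',\varepsilon'>0$ there
is a $C_0$ for which the following holds. Let $H$ be a $k$-graph with $M$ vertices
and $E$ edges. Let $\cF$ be a family of vertex sets, closed under taking
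supersets, each member of which has at least $\varepsilon'M$ vertices and spans at
least $\varepsilon'E$ edges. Suppose that $\tau\in(0,1)$ satisfies
\begin{equation}\label{eq:codegree}
\Delta_\ell(H)\le c'\tau^{\ell-1}E/M\qquad(1\le\ell\le k).
\end{equation}
Then every independent set $I$ has a subset $T$ of size at most $C_0\tau M$ such
that $I\setminus T\subseteq f(T)$, where $f(T)$ depends only on $T$ and is not in
$\cF$.

If $E\le\delta DM$, the proposition holds with $f\equiv V$. Otherwise let $\cF$
consist of the sets spanning more than $\delta DM$ edges, and put
$\varepsilon'=\delta/c$, $c'=c/\delta$ and $\tau=D^{-1/(k-1)}$. The conditions on
$\cF$ and the case $\ell=1$ of \eqref{eq:codegree} follow from
$\Delta_1(H)\le cD$. For $2\le\ell\le k$ we have
$\Delta_\ell(H)\le c\le c\tau^{\ell-1}D\le c'\tau^{\ell-1}E/M$. The theorem
therefore applies. Where it does not define $f(T)$, we set $f(T)=\emptyset$.
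\end{proof}

\section{Short Cycles Are Not Needed}

The proof of Proposition~\ref{prop:main} has one geometric step and three
combinatorial ones. In section~\ref{subs:psi} we realize $\Gamma$ in $\R^d$ by a
polynomial embedding. In section~\ref{subs:cycles} we count its short cycles. In
section~\ref{subs:random} we show that a sparse random set of words is
essentially as hard to color as $G$. In section~\ref{subs:wrap} we delete a small
part of this set and deduce the theorems.

\subsection{The polynomial embedding $\psi$}\label{subs:psi}

Choose orthonormal coordinates in $\R^d$ so that the points of $P$ have distinct
first coordinates. Identify $\R^d$ with $\C\times\R^{d-2}$, and write
$a=(z(a),y(a))$ for $a\in P$. Then $z$ is one-to-one on $P$. For $x\in\T$ and
$v\in W$ define
\begin{equation}\label{eq:psi}
\psi_x(v)=\Big(\sum_{i=1}^N z(v(i))\,x^i,\ y(\pi(v))\Big).
\end{equation}
In the plane, $\psi_x(v)$ is just the value at $x$ of the polynomial whose
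sequence of coefficients is $v$.

\begin{propos}\label{prop:psi}
For all but countably many $x\in\T$, the map $\psi_x$ is one-to-one and is an
isomorphism from $\Gamma$ onto $H_\cX(\psi_x(W))$. Moreover,
$\|\psi_x(u)-\psi_x(v)\|=\|\pi(u)-\pi(v)\|$ whenever $u$ and $v$ lie in a common
block.
\end{propos}
\begin{proof}
If $u$ and $v$ lie in a block with free position $i$, and $a=\pi(u)$, $b=\pi(v)$,
then
$$\psi_x(u)-\psi_x(v)=\big((z(a)-z(b))x^i,\ y(a)-y(b)\big).$$
This vector has length $\|a-b\|$ for every $x\in\T$, which is the last assertion.

Suppose next that $u$ and $v$ differ in at least two positions. Let $i<j$ be the
first and the last of them, and put $\alpha_s=z(u(s))-z(v(s))$. For $x\in\T$,
$$\|\psi_x(u)-\psi_x(v)\|^2=\sum_{s,s'=i}^{j}\alpha_s\overline{\alpha_{s'}}\,x^{s-s'}
+\|y(\pi(u))-y(\pi(v))\|^2.$$
In this Laurent polynomial the coefficient of $x^{j-i}$ is
$\alpha_j\overline{\alpha_i}\ne0$. It is thus non-constant, and takes each value
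at finitely many points only.

Let $\Lambda$ be the countable set consisting of $0$ and of all distances
occurring in members of $\cX$. After discarding countably many $x$, we have
$\|\psi_x(u)-\psi_x(v)\|\notin\Lambda$ for all $u,v$ that differ in at least two
positions. Together with the first paragraph, this shows that $\psi_x$ is
one-to-one. By Observation~\ref{obs:blocks}(iii) it also shows that every set of
words whose image is congruent to a member of $\cX$ lies in a block. For a subset
$e$ of a block, $\psi_x(e)$ is congruent to $\pi(e)$. So $\psi_x(e)$ is congruent
to a member of $\cX$ exactly when $e$ is an edge of $\Gamma$.
\end{proof}

\subsection{The short cycles of $\Gamma$}\label{subs:cycles}

A walk of $\ell$ steps in $\Gamma$ has $D$ blocks to choose from at each step. A
closed walk has this freedom in only half of its steps.

\begin{obs}\label{obs:cycles}
For $3\le\ell\le D$, the number of cycles of length $\ell$ in $\Gamma$ is at most
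$w(2kh)^\ell(\ell D)^{\ell/2}$.
\end{obs}
\begin{proof}
Consider a cycle $v_1,e_1,\dots,v_\ell,e_\ell$, and let $i_j$ be the unique
position in which $v_j$ and $v_{j+1}$ differ. Call step $j$ \emph{new} if
$i_j\notin\{i_1,\dots,i_{j-1}\}$. As the cycle returns to $v_1$, a position which
is changed must be changed at least twice. Hence the number $s$ of new steps is at
most $\ell/2$.

There are $w$ choices for $v_1$ and at most $2^\ell$ for the set of new steps.
Given the cycle up to $v_j$, there are at most $D$ choices for the block of $e_j$
if step $j$ is new. Otherwise there are at most $\ell$, since the block is
determined by $v_j$ and $i_j$. Given the block, there are at most $kh$ choices for
$e_j$ and $v_{j+1}$. It remains to note that
$D^s\ell^{\ell-s}\le(\ell D)^{\ell/2}$ when $s\le\ell/2$ and $\ell\le D$.
\end{proof}

\subsection{Showing that a random set of words is hard to color}\label{subs:random}

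Put $\eta=\varepsilon/10$, and let $C_0$ be given by
Proposition~\ref{prop:containers} for $c=hr^k$ and $\delta=\eta/(nr)$. Fix
$K\ge\max(1,C_0)$ so large that $\theta=C_0/K$ satisfies
\begin{equation}\label{eq:theta}
r\theta\log(e/\theta)\le\eta^2/6.
\end{equation}
These constants do not depend on $D$ or on $g$. Set
$$p=KD^{-1/(k-1)},$$
and assume that $D$ is large enough for $p<1$ to hold. Let $R\subseteq W$ contain
each word independently with probability $p$. We use Chernoff's inequality in the
following form: if $Z$ is a binomial variable with mean $\mu\le pw$, then each of
the events $Z\ge\mu+\eta pw$ and $Z\le\mu-\eta pw$ has probability at most
$\exp(-\eta^2pw/3)$.

\begin{propos}\label{prop:random}
With probability at least $1-2^{r^k}\exp(-\eta^2pw/6)$ the following holds. For
every rule $\cA$ with $r$ colors, every set $Y\subseteq R$ which is
$\cA$-colorable in $\Gamma$ satisfies $|Y|\le(\beta_\cA(G)+3\eta)pw$.
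\end{propos}
\begin{proof}
Fix $\cA$ and write $\beta=\beta_\cA(G)$. Let $H$ be the $k$-graph on $W\times[r]$
in which $\{(v_1,a_1),\dots,(v_k,a_k)\}$ is an edge if $\{v_1,\dots,v_k\}$ is an
edge of $\Gamma$ and the multiset $\{a_1,\dots,a_k\}$ belongs to $\cA$. By
Observation~\ref{obs:blocks} we have $\Delta_1(H)\le cD$ and $\Delta_2(H)\le c$.
Let $f$ be the map given by Proposition~\ref{prop:containers}, with $M=rw$. The
bound on $|T|$ in that proposition is
$$t=C_0D^{-1/(k-1)}rw=r\theta pw,$$
and $t\le\eta pw$ by \eqref{eq:theta}. For $T\subseteq W\times[r]$, denote the
projections of $T$ and of $f(T)$ to $W$ by $T'$ and $A(T)$ respectively.

We first show that for every $T$,
\begin{equation}\label{eq:container}
|A(T)|\le(\beta+\eta)w.
\end{equation}
Call a block \emph{spoiled} if it contains the projection of an edge of $H$ lying
in $f(T)$. There are at most $\delta DM=\eta wD/n$ spoiled blocks. Give each
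$v\in A(T)$ a color $a$ with $(v,a)\in f(T)$. In a block which is not spoiled, no
edge contained in $A(T)$ receives a forbidden multiset. Since the block induces a
copy of $G$, it contains at most $\beta n$ words of $A(T)$. Counting incidences
between $A(T)$ and the blocks, we obtain
$$D|A(T)|\le\beta n\cdot\frac{wD}{n}+n\cdot\frac{\eta wD}{n},$$
which is \eqref{eq:container}.

For each $T$ with $|T|=|T'|\le t$, let $\mathcal{E}_T$ be the event that
$$T'\subseteq R\qquad\text{and}\qquad|R\cap(A(T)\setminus T')|>(\beta+2\eta)pw.$$
The two conditions concern disjoint sets of words and are therefore independent.
By \eqref{eq:container} and Chernoff's inequality,
$\Pr(\mathcal{E}_T)\le p^{|T|}\exp(-\eta^2pw/3)$. There are $\binom wj r^j$ such
sets $T$ of size $j$. As $rpw=t/\theta$ and $\theta\le1$, it follows from
\eqref{eq:theta} that
$$\sum_{0\le j\le t}\binom wj r^jp^j\le\sum_{0\le j\le t}\frac{(t/\theta)^j}{j!}
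\le(e/\theta)^t\le\exp(\eta^2pw/6).$$
So the probability that some $\mathcal{E}_T$ occurs is at most
$\exp(-\eta^2pw/6)$.

Suppose that none occurs, and let $\varphi:Y\to[r]$ show that $Y\subseteq R$ is
$\cA$-colorable. The set $I=\{(v,\varphi(v)):v\in Y\}$ is independent in $H$, so it
has a subset $T$ with $|T|\le t$ and $I\subseteq T\cup f(T)$. Then $|T|=|T'|$,
$T'\subseteq R$ and $Y\subseteq T'\cup A(T)$. Since $\mathcal{E}_T$ does not occur,
$$|Y|\le t+(\beta+2\eta)pw\le(\beta+3\eta)pw.$$
A union bound over the rules completes the proof.
\end{proof}

\subsection{Removing the short cycles}\label{subs:wrap}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Set
$$\Delta=12hK^{k-1}/\eta,\qquad B=2khK^{k-1},\qquad
D=\max\{D_0,\lceil4B^2g\rceil\},$$
where $D_0$ is a sufficiently large integer which does not depend on $g$. Let
$\Gamma[R]$ be the $k$-graph induced on $R$. We obtain $R^*$ from $R$ by deleting
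\begin{enumerate}[(1)]
\item every word whose degree in $\Gamma[R]$ exceeds $\Delta$,
\item every word lying in a block that contains more than $k$ words of $R$,
\item one word from each loose cycle of length at most $g$ in $\Gamma[R]$.
\end{enumerate}

We bound the expected number of deletions of each kind. Given that $v\in R$, the
expected degree of $v$ in $\Gamma[R]$ is at most $Dhp^{k-1}=hK^{k-1}$. By Markov's
inequality, (1) contributes at most $\eta pw/12$. Given that $v\in R$, the
probability that some block through $v$ contains $k$ further words of $R$ is at
most $Dn^kp^k$. So (2) contributes at most $(nK)^kD^{-1/(k-1)}pw$. A loose cycle of
length $\ell$ lies in $R$ with probability $p^{(k-1)\ell}=(K^{k-1}/D)^\ell$. For
$\ell\le g$ we have $B^2\ell/D\le1/4$, so by Observation~\ref{obs:cycles}, (3)
contributes at most
$$w\sum_{\ell=3}^g\Big(\frac{B^2\ell}{D}\Big)^{\ell/2}
\le\frac{wB^3}{D^{3/2}}\sum_{\ell\ge3}\ell^{3/2}2^{3-\ell}
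\le\frac{48B^3w}{D^{3/2}}\le\frac{48B^3}{D^{1/2}}\,pw.$$
The last inequality uses $p\ge1/D$.

If $D_0$ is large, each of the three contributions is at most $\eta pw/12$. Thus
with probability at least $3/4$, no more than $\eta pw$ words are deleted. Also
$pw\ge2^{D-1}/D$. So if $D_0$ is large, the inequality $|R|\ge(1-\eta)pw$ and the
conclusion of Proposition~\ref{prop:random} each fail with probability less than
$1/4$. Fix an outcome for which all three events hold. Then
$|R^*|\ge(1-2\eta)pw>0$, and for every rule $\cA$ with $r$ colors,
\begin{equation}\label{eq:final}
\beta_\cA(\Gamma[R^*])\le\frac{\beta_\cA(G)+3\eta}{1-2\eta}
\le\beta_\cA(G)+\frac{5\eta}{1-2\eta}\le\beta_\cA(G)+\varepsilon.
\end{equation}

By (1), the maximum degree of $\Gamma[R^*]$ is at most $\Delta$. By (2), each block
contains at most one of its edges, so no two of its edges share more than one
word. By (3) and Observation~\ref{obs:loose}, its girth is larger than $g$.

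Take $x$ as in Proposition~\ref{prop:psi}, and let $S=\psi_x(R^*)$. Then $H_\cX(S)$
is isomorphic to $\Gamma[R^*]$. This gives (a) for any $C\ge\Delta$, and (c) by
\eqref{eq:final}. The map $\pi\circ\psi_x^{-1}$ satisfies (b). Finally,
$|S|\le n^N\le n^{nD}$ and $D\le(D_0+4B^2+1)g$, so $|S|\le C^g$ for a constant $C$
which does not depend on $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
We may assume that $\varepsilon<1/|P|$. Apply Proposition~\ref{prop:main} with $\cX$
consisting of one pair at distance one. This gives (a) and the homomorphism to
$U(P)$. For the rule which forbids all pairs, $\beta_\cA$ is the independence
ratio, and (c) follows.

Let $F$ be a graph with at least one and at most $r$ vertices. Adding isolated
vertices to $F$ does not change which graphs map to it, so we may assume that
$V(F)=[r]$. Let $\cA$ consist of the two-element multisets which are not edges of
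$F$. A graph has a homomorphism to $F$ exactly when its $\beta_\cA$ equals one. If
$U(P)$ has none, then $\beta_\cA(U(P))\le1-1/|P|$. Hence $\beta_\cA(U(S))<1$, and
$U(S)$ has none either.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The number $\chi(\R^d)$ is finite, so by the de Bruijn--Erd\H{o}s theorem \cite{dBE}
it is the chromatic number of $U(P)$ for some finite $P\subset\R^d$. Apply
Theorem~\ref{thm:hom} with $r=\chi(\R^d)-1$. Taking $F=K_r$ in (b) shows that $U(S)$
is not $r$-colorable, and it is $(r+1)$-colorable because $S\subset\R^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
By compactness there is a finite $P\subset\R^d$, every $r$-coloring of which contains
a monochromatic congruent copy of $X$. Let $\cX=\{X\}$, and let $\cA$ consist of the
$r$ multisets that use a single color. Then $\beta_\cA(H_\cX(P))\le1-1/|P|$.
Proposition~\ref{prop:main}, with $\varepsilon<1/|P|$, gives a finite set $S$ for
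which $H_\cX(S)$ has girth larger than $g$ and $\beta_\cA(H_\cX(S))<1$.
\end{proof}

Since $\cX$ may be countably infinite, the proof of Theorem~\ref{thm:hom} applies to
any countable set of forbidden distances. For example, Davies \cite{Da24} proved that
no finite coloring of the plane avoids monochromatic pairs at odd integer distances.
It follows that the graph of all odd distances in a finite planar set can have
arbitrarily large girth and chromatic number at the same time.

\subsection{Open problems}

The embedding \eqref{eq:psi} adds up rotated copies of $P$, and so it relies on the
translations of Euclidean space. We do not know what should replace it in the other
geometries of constant curvature.

\begin{problem}
Fix a distance on a two-dimensional sphere, or in the hyperbolic plane. Is the
chromatic number of the corresponding distance graph attained by finite subgraphs of
arbitrarily large girth?
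\end{problem}

Our bound on the degrees does not depend on the girth, but it is very large.

\begin{problem}
What is the least $\Delta$ for which the plane contains $5$-chromatic unit distance
graphs of maximum degree $\Delta$ and arbitrarily large girth?
\end{problem}

Likewise, although the size of our sets has the right type of growth in $g$, they are
far too large to be written down. For comparison, a $4$-chromatic unit distance graph
of girth five is known with $43$ vertices \cite{Sh}.

\begin{problem}
Find an explicit $5$-chromatic unit distance graph of girth five in the plane which is
small enough to be checked by computer.
\end{problem}

\end{document}
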